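# The number of components of the Gaussian mixture NPMLE: exact asymptotics for compactly supported mixing distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many atoms the nonparametric maximum likelihood estimator selects in a univariate Gaussian location mixture. For every compactly supported mixing distribution $G$, this number is asymptotic in probability to $m_n(G)+\lambda\sqrt{2\log n}$. Here $m_n(G)$ is given explicitly by the orthogonal polynomials of $G$, and $\lambda$ is a universal positive constant. For a finite mixture the count is therefore of order $\sqrt{\log n}$, which answers a question of Polyanskiy and Wu. If $G$ has a density bounded below on an interval, the count is asymptotic to $\log n/(2\log\log n)$. The proof starts from a Gaussian-weighted Gagliardo–Nirenberg inequality, which turns a Hellinger bound into pointwise bounds strong enough to linearize the likelihood equations.

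## 1 Introduction

Let $X_1,\dots,X_n$ be i.i.d. with density
$$f(x)=\int\varphi(x-t)\,G(dt),$$
where $\varphi$ is the standard normal density and $G$ is unknown. The nonparametric maximum likelihood estimator (NPMLE) $\hat G$ of Kiefer and Wolfowitz (1956) maximizes the likelihood over all probability measures on $\mathbb R$. It is a basic tool of empirical Bayes inference (Jiang and Zhang, 2009; Koenker and Mizera, 2014). Although nothing penalizes its complexity, $\hat G$ is discrete, with $N_n\le n$ atoms (Lindsay, 1983). It thus selects a model size by itself.

The accuracy of the fitted density is well understood. Ghosal and van der Vaart (2001) and Zhang (2009) proved nearly parametric Hellinger rates. Chen and Wu (2026), Hundrieser and Manole (2026) and Wang and Li (2026) sharpened the logarithmic factors, and Zhang and Volgushev (2026) studied adaptation to finitely supported $G$.

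Less is known about the model size. Polyanskiy and Wu (2020) proved that $N_n=O(\log n)$ with high probability for sub-Gaussian $G$. This order is attained when $G$ is a nondegenerate Gaussian. Jiang (2026) gave polylogarithmic bounds for a randomly reweighted multivariate estimator. The lower bound for Gaussian $G$ comes from approximation theory, so it gives nothing when $G$ has finitely many atoms. Polyanskiy and Wu left this case open.

> ***Q1**: If the sample comes from a finite mixture, for example from $\mathcal N(0,1)$, does the NPMLE have order $\log n$ atoms? If not, how many does it have?*

When $G$ has compact support, $O(\log n/\log\log n)$ components suffice to approximate $f$ within the statistical error (see Polyanskiy and Wu, 2020; Ma, Wu and Yang, 2024). A particular $G$ may need far fewer. To our knowledge, $O(\log n)$ has remained the best bound on $N_n$ here too.

> ***Q2**: Does the size of the NPMLE adapt to the number of components that the true density requires?*

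**Contribution.**

1. We find the first-order asymptotics of $N_n$ for every compactly supported $G$ (Theorem 3.5).
2. For all finite mixtures, $N_n/\sqrt{2\log n}$ converges to the same constant $\lambda\in(0,\infty)$. This settles Q1.
3. Whenever approximating $f$ requires many more than $\sqrt{\log n}$ components, the NPMLE uses the necessary number up to a factor $1+o(1)$. This settles Q2.

The starting point is an idea of Yakovlev, Markovich and Puchkin (2025) from score matching. They use Hermite expansions to prove a weighted Gagliardo–Nirenberg inequality, and let its order grow with $n$. An $L^2$ error bound then passes to derivatives at almost no cost. Related passages from densities to derivatives appear in Jiang and Zhang (2009) and Chen and Wu (2026).

We borrow three further ideas. Counting atoms as zeros of an entire function is due to Polyanskiy and Wu (2020). Comparing mixing distributions by polynomial interpolation follows Wu and Yang (2020). The Gaussian process below is familiar from the two-component likelihood ratio test (Hartigan, 1985; Bickel and Chernoff, 1993; Liu and Shao, 2004).

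**Paper structure.** Section 2 recalls the facts we use, and Section 3 states the results. Section 4 proves the main theorem. The supporting statements are proved in the appendices.

**Notation.** Put $\ell=\log n$ and $b=\sqrt{2\ell}$. Constants $C,c>0$ may depend on $G$ and change from line to line. We write $u\lesssim v$ for $u\le Cv$, and $u\lessapprox v$ for $u\le\ell^Cv$. The law of $X_1$ is $P$, the empirical measure is $P_n$, and $\hat f=\varphi*\hat G$. For complex $z$, let $\varphi_z(x)=\varphi(x-z)$ and $e_z(x)=e^{zx-z^2/2}$.

## 2 Preliminaries and notations

**Optimality conditions.** The NPMLE is unique and is supported in $[\min_iX_i,\max_iX_i]$. The entire function
$$D(z)=\frac1n\sum_{i=1}^n\frac{\varphi_z(X_i)}{\hat f(X_i)}-1$$
is nonpositive on $\mathbb R$ and vanishes on $\operatorname{supp}\hat G$ (Lindsay, 1983; Lindsay and Roeder, 1993). Each atom is therefore a zero of $D$ of multiplicity at least two.

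**Hellinger rate.** Let $H^2(p,q)=\int(\sqrt p-\sqrt q)^2$. If $G$ has compact support, then $H^2(\hat f,f)\lesssim\ell^2/n$ with probability tending to one (Zhang, 2009, Theorem 1).

**Orthogonal polynomials.** Define
$$d_m=\min\Big\{\int p^2\,dG:\ p\text{ is monic of degree }m\Big\}.$$
If $G$ is supported in $[-M,M]$, a minimizer can be chosen with all its roots in $[-M,M]$. Multiplying it by $t$ shows that $d_{m+1}\le M^2d_m$.

**A Gaussian process.** Let $K(z)=e^{-z^2/2}$ and
$$Z(z)=e^{-z^2/2}\sum_{j\ge0}\xi_j\frac{z^j}{\sqrt{j!}},\qquad \xi_j\text{ i.i.d. }\mathcal N(0,1).$$
On $\mathbb R$, this process is stationary with covariance function $K$. We have $K=\kappa*\kappa$ for $\kappa(x)=(2/\pi)^{1/4}e^{-x^2}$. The Cameron–Martin space of $Z$ is $\mathbb H=\{\kappa*u:u\in L^2(\mathbb R)\}$, with $\|\kappa*u\|_{\mathbb H}=\|u\|_2$. By Bargmann (1961), it consists of the entire functions $h$, real on $\mathbb R$, for which
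$$\iint|h(x+iy)|^2e^{-2y^2}dx\,dy<\infty. \tag{1}$$

**Zeros of analytic functions.** Let $F$ be analytic with $|F|\le e^A$ in a disc or strip whose Green function is $\mathcal G$. The Poisson–Jensen inequality states that
$$\sum_{t:\,F(t)=0}\mathcal G(z,t)\le A-\log|F(z)|, \tag{2}$$
where zeros are counted with multiplicity. For a disc centered at $z$, it follows that the concentric disc of half the radius contains at most $(A-\log|F(z)|)/\log2$ zeros.

## 3 Results

**Assumption 3.1.** The distribution $G$ is fixed and has compact support.

The problem is translation invariant. We may therefore take the convex hull of $\operatorname{supp}G$ to be $[-M,M]$, with $M\ge0$.

### 3.1 Pointwise bounds from a weighted Gagliardo–Nirenberg inequality

The function $D$ depends on the values of $\hat f$ at the observations, which an integrated error bound does not directly control. The following lemma supplies that control.

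**Lemma 3.2.** *Let $p,q$ be unit-variance Gaussian location mixtures with $H(p,q)\le\varepsilon\le e^{-3}$. Then, for all $x\in\mathbb R$ and with an absolute constant,*
$$|p(x)-q(x)|+|p'(x)-q'(x)|\lesssim\log^5(1/\varepsilon)\,\big(\varepsilon\sqrt{q(x)}+\varepsilon^2\big).$$

The proof is in Appendix A. The factor $\sqrt{q(x)}$ keeps the relative error of $\hat f$ small almost up to the edge of the sample. The derivative bound lets us integrate by parts against $P_n-P$, even though $\hat f$ depends on the data.

### 3.2 The limiting problem

Given a function $Y$ on $\mathbb R$, say that a nonnegative Radon measure $\mu$ *solves the problem for $Y$* if
$$Y-K*\mu\le0\ \text{ on }\mathbb R,\qquad Y-K*\mu=0\ \text{ on }\operatorname{supp}\mu. \tag{3}$$
For $Y=Z$, these are formally the optimality conditions for fitting white noise by a nonnegative Gaussian mixture.

**Proposition 3.3.** *Almost surely, the problem for $Z$ has a unique solution $\mu_Z$, and this solution is a measurable function of $Z$. Moreover, every real zero of $Z-K*\mu_Z$ has multiplicity exactly two and is an atom of $\mu_Z$.*

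The proof is in Appendix B. Polyanskiy and Sellke (2025) proved an analogous nondegeneracy property for the NPMLE at a fixed sample size.

By uniqueness, $\operatorname{supp}\mu_Z$ is a stationary point process. Its intensity is
$$\lambda=\mathbb E\,\#\big(\operatorname{supp}\mu_Z\cap[0,1)\big).$$
Since $Z$ takes positive values, $\mu_Z\neq0$ and $\lambda>0$. Finiteness of $\lambda$ is part of the theorem below.

### 3.3 The number of atoms

**Definition 3.4.** The effective order of $G$ at sample size $n$ is
$$m_n(G)=\min\{m\ge1:\ n\,d_m^2\le(2m)!\}.$$

**Theorem 3.5.** *The constant $\lambda$ is finite. Under Assumption 3.1,*
$$\frac{N_n}{m_n(G)+\lambda\sqrt{2\log n}}\longrightarrow1\quad\text{in probability}.$$

**Corollary 3.6.** *Under Assumption 3.1:*

1. *If $G$ has finite support, then $N_n/\sqrt{2\log n}\to\lambda$ in probability.*
2. *In all cases, $N_n\le(\tfrac12+o_P(1))\log n/\log\log n$.*
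3. *If $G$ dominates a positive multiple of Lebesgue measure on some interval, then $N_n=(\tfrac12+o_P(1))\log n/\log\log n$.*

*Proof.* If $G$ has $k$ atoms, then $d_k=0$, so $m_n\le k$. In general $d_m\le M^{2m}$. In the third case, the norms of the monic Legendre polynomials also give $d_m\ge c^m$. Stirling's formula finishes the proof. ∎

Thus the $O(\log n)$ bound is not tight for any compactly supported $G$. The NPMLE nevertheless overestimates the order of every finite mixture by a diverging amount.

The two terms in Theorem 3.5 have different origins. The first is forced by approximation. Steps 2 and 3 below show that any mixing distribution on $[-2b,2b]$ with squared Hellinger error $\lessapprox1/n$ has at least $m_n-o(m_n+\sqrt\ell)$ atoms. The second term counts atoms of very small mass that fit noise. They occur with intensity $\lambda$ across an interval of length asymptotic to $\sqrt{2\log n}$. We do not have a closed form for $\lambda$.

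## 4 Proof of Theorem 3.5

Write $m=m_n(G)$, and set
$$r=\sqrt{2m}+\ell^{1/5},\qquad R=\ell^{1/20},\qquad B=b-R.$$
Since $m\lesssim\ell/\log\ell$, we have $r=o(b)$. Also $r^2/2=m+o(m+\sqrt\ell)$. Throughout, $n$ is sufficiently large.

Steps 1 and 2 are preparatory. Steps 3 and 4 count the atoms with $|\theta|\lesssim r$. Step 5 counts those from there up to about $b/2$, and Step 6 shows that few lie farther out.

**Step 1: linearizing the optimality conditions.** The function $\Lambda=\log(f/\varphi)$ is $M$-Lipschitz, and $\Lambda'(x)\to\pm M$ as $x\to\pm\infty$. Define
$$w(x)=\min\{1,(nf(x))^{-1/2}\}.$$
Then $w\le e^{-2b}$ on $[-B,B]$, and $f(\pm B)=n^{-1+o(1)}$. Let $b_\pm=\pm b+O(1)$ be the two solutions of $nf(x)=1$.

Let $\mathcal E$ be the event on which:

- $H^2(\hat f,f)\lesssim\ell^2/n$;
- all observations lie in $[b_-,b_+]$;
- $|P_n(I)-P(I)|\lessapprox\sqrt{f(x)/n}+1/n$ for every interval $I$ of length at most $1/b$ and every $x\in I$.

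The second property fails with probability $O(1/b)$. The third follows from the second, Bernstein's inequality, and a union bound over a grid of mesh $1/n$ in $[-2b,2b]$. Hence $\mathbb P(\mathcal E)\to1$. We work on $\mathcal E$, and will twice intersect it with further events of probability tending to one. Lemma 3.2 gives
$$|\hat f-f|+|\hat f'-f'|\lessapprox\sqrt{f/n}+1/n\quad\text{on }\mathbb R. \tag{4}$$

Introduce the signed measures
$$\nu(dx)=\frac{P_n(dx)-\hat f(x)\,dx}{\hat f(x)},\qquad \tau(dx)=\frac{P_n(dx)-\hat f(x)\,dx}{f(x)}.$$
Then $D(z)=\int\varphi_z\,d\nu$, while $\tau$ is affine in $\hat G$. Because $D\le0$, the measure $|\nu|$ has bounded mass on unit intervals.

**Lemma 4.1.** *On $\mathcal E$, every smooth, rapidly decreasing $\psi:\mathbb R\to\mathbb C$ satisfies, with $[\psi]=|\psi|+|\psi'|$,*
$$\Big|\int\psi\,d\nu\Big|\lessapprox\int[\psi]w,\qquad
\Big|\int\psi\,d\nu-\int_{-B}^B\psi\,d\tau\Big|\lessapprox e^{-2b}\int[\psi]w+\int_{|x|>B}[\psi]w.$$

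To apply (2), we also need points where $|D|$ is not too small. They will come from negative values of the empirical process.

**Lemma 4.2.** *Let $L\le b$. Suppose that the real functions $g_1,\dots,g_L$ satisfy*
$$\|g_i\|_\infty\le\sqrt n\,e^{-b},\qquad \operatorname{Var}_Pg_i\in[0.9,1.1],\qquad \sum_{i,j}|\operatorname{Cov}_P(g_i,g_j)|\lesssim L.$$
*Then, for every fixed integer $k\geq1$,*
$$\mathbb P\big(\sqrt n(P_n-P)g_i>-\tfrac12\text{ for all }i\big)\le C_kL^{-k}.$$

Both lemmas are proved in Appendix C. For real $\theta$, put
$$s(\theta)=\exp\Big\{\frac{\theta^2}2-\frac{\Lambda(2\theta)}2+\frac{M^2}4\Big\},\qquad u_\theta=\frac{\varphi_\theta}{s(\theta)\sqrt f}.$$
Direct computation gives
$$u_\theta(x)=(2\pi)^{-1/4}\exp\Big\{-\frac{(x-2\theta)^2}4-\frac{\Lambda(x)-\Lambda(2\theta)}2-\frac{M^2}4\Big\}\lesssim e^{-(x-2\theta)^2/5}. \tag{5}$$
Apply Lemma 4.1 with $\psi=\varphi_z$, using $w\le(nf)^{-1/2}$ and $\log\ell=o(r)$. For $|z|=O(r)$, this yields
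$$\sqrt n\,|D(z)|\le e^{|z|^2/2+Cr}. \tag{6}$$

**Step 2: comparing moments.** Let
$$\Delta(z)=\int e^{zt}\,d(\hat G-G)(t)=\int e_z(\hat f-f).$$
Use (4) for $B<|x|\le4b$, and $\hat f+f\le2\varphi(|x|-2b)$ beyond that range. For $z=o(b)$ we obtain
$$\Delta(z)=\int_{-B}^Be_z(\hat f-f)+O(n^{-1+o(1)}). \tag{7}$$
Since $\int|e_z|\sqrt f\lesssim e^{|z|^2/2+M|z|}$, it follows that $|\Delta(z)|\le n^{-1/2}e^{|z|^2/2+Cr}$ for $|z|\le r$.

Cauchy's estimate on the circle of radius $\sqrt j$ now gives, with $\eta=n^{-1/2}e^{Cr}$,
$$\Big|\int t^j\,d(\hat G-G)\Big|\le\eta\sqrt{j!},\qquad j\le2m. \tag{8}$$
We have $\sum_i\binom jiM^{j-i}\sqrt{i!}\le\sqrt{j!}\,e^{M\sqrt j}$. After enlarging $C$, the bound (8) therefore also holds with $t^j$ replaced by any monic polynomial of degree $j$ with roots in $[-M,M]$.

Let $p$ attain $d_m$. List its roots twice each as $a_1,\dots,a_{2m}$, and put $\Pi_j(t)=\prod_{i\le j}(t-a_i)$, so that $\Pi_{2m}=p^2$. By the preceding bound and Definition 3.4,
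$$\Big|\int\Pi_j\,d(\hat G-G)\Big|\le\eta\sqrt{j!},\qquad\int p^2\,d(\hat G+G)\le3\eta\sqrt{(2m)!}. \tag{9}$$
Note also that $\sqrt{j!}\le r^j$ for $j\le2m$.

For an entire function $F$, Newton's interpolation formula reads
$$F=\sum_{j<2m}c_j\Pi_j+p^2\tilde F, \tag{10}$$
where $c_j$ and $\tilde F(t)$ are divided differences of $F$. Suppose $|F|\le S$ on the circle of radius $3r$. The contour formula for divided differences gives $|c_j|\le2S(2r)^{-j}$, and $|\tilde F|\le2S(2r)^{-2m}$ on $[-r,r]$. For real $|t|>r$, the sum in (10) is at most $SC^mr^{-2m}p(t)^2$ in absolute value. Hence (9) implies
$$\Big|\int_{|t|\le r}F\,d\hat G-\int F\,dG\Big|\le\eta\,C^mS.$$
Take $F(t)=\varphi(x-t)$ and $S=\varphi(x)e^{3r|x|+9r^2/2}$. For a sufficiently large constant $C_0$ and $\theta_0=C_0r$, we get
$$\sqrt{\frac n{f(x)}}\,\Big|\int_{|t|\le r}\varphi_t(x)\,\hat G(dt)-f(x)\Big|\le e^{-r^2},\qquad|x|\ge2\theta_0. \tag{11}$$

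**Step 3: a lower bound in the central zone.** We show that $[-r,r]$ contains at least $m-o(m+\sqrt\ell)$ atoms. We may assume $m>\ell^{2/5}$, so that $r\le3\sqrt m$.

Suppose the interval contains $k<m$ atoms, and let $q$ be the monic polynomial with these roots. For $|t|>r$ we have $q^2\le C^mr^{2k-2m}p^2$. Using (9) for the first term below and (8) for the second,
$$d_k\le\int_{|t|>r}q^2\,d\hat G+\Big|\int q^2\,d(\hat G-G)\Big|\le\eta\,C^mr^{2k}.$$
Minimality of $m$ gives
$$\sqrt{(2m-2)!/n}<d_{m-1}\le C^md_k.$$
Together these inequalities give $m^m\le C^mm^k$. Thus $k\ge m-Cm/\log m$.

**Step 4: an upper bound in the central zone.** Let $r+r^{2/3}\le|\theta|\le3\theta_0$, and apply (10) to $F(t)=e^{\theta t}$. By the mean value theorem for divided differences, $\tilde F\ge0$ on $\mathbb R$ and
$$|c_j|\le\frac{|\theta|^je^{M|\theta|}}{j!},\qquad \tilde F\le\frac{\theta^{2m}e^{M|\theta|}}{(2m)!}\ \text{ on }[-M,M].$$
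Drop the nonnegative term $\int p^2\tilde F\,d\hat G$ and use (9). Since $|\theta|^j/\sqrt{j!}\le e^{\theta^2/2-(|\theta|-\sqrt j)^2/2}$, we obtain
$$\sqrt n\,\Delta(\theta)\ge-\exp\{\theta^2/2+Cr-r^{4/3}/2\}. \tag{12}$$

Let $\sigma_\theta^2=Pe_\theta^2=e^{\theta^2}\int e^{2\theta t}G(dt)$, so that $\sigma_\theta\ge e^{\theta^2/2-M|\theta|}$. Put $g_\theta=\mathbf 1_{[-B,B]}e_\theta/\sigma_\theta$. Apply Lemma 4.1 to
$$\psi=fe_\theta=\int\varphi_{\theta+t}\,e^{\theta t}\,G(dt).$$
Together with (7) and (12), it gives, uniformly in $\theta$,
$$\frac{\sqrt n}{\sigma_\theta}\int D(\theta+t)e^{\theta t}G(dt)\le\sqrt n(P_n-P)g_\theta+o(1). \tag{13}$$

We have $\|g_\theta\|_\infty=n^{o(1)}$ and $Pg_\theta^2\to1$. By Cauchy–Schwarz, $Pg_\theta\le e^{-\theta^2/2}$ and $Pg_\theta g_t\le e^{-(\theta-t)^2/2}$. Lemma 4.2 therefore applies at consecutive integers. By a union bound, we may assume that each interval of length $R$ in our range contains an integer $\theta$ with $\sqrt n(P_n-P)g_\theta\le-1/2$. By (13), within distance $M$ of such an integer there is a point $\theta'$ with
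$$\sqrt n\,|D(\theta')|\ge e^{\theta'^2/2-Cr}. \tag{14}$$

Choose two such points $\theta_-<0<\theta_+$ with $r\le|\theta_\pm|\le r_1:=r+2r^{2/3}$. Consider the disc centered at $0$ of radius $\rho=r+r^{5/6}$. For real arguments its Green function is
$$\mathcal G(\theta,t)=\log\coth\big|\operatorname{artanh}(\theta/\rho)-\operatorname{artanh}(t/\rho)\big|.$$
Since $\log\coth$ is convex and decreasing, every $t\in(\theta_-,\theta_+)$ satisfies
$$\mathcal G(\theta_-,t)+\mathcal G(\theta_+,t)\ge2\log(\rho/r_1).$$
Add the inequalities (2) at $\theta_-$ and $\theta_+$, using (6) and (14). Atoms are at least double zeros, so their number in $(\theta_-,\theta_+)$ is at most
$$\frac{\rho^2-r^2+Cr}{4\log(\rho/r_1)}=(1+o(1))\frac{r^2}2.$$

The rest of $[-2\theta_0,2\theta_0]$ is covered by $O(\sqrt r)$ intervals of radius $2\sqrt r$ whose centers $\theta'$ satisfy (14). Apply (2) to $\sqrt nD(\theta'+\zeta)e^{-\theta'\zeta-\theta'^2/2}$ on $|\zeta|<4\sqrt r$. Each of these intervals contains $O(r)$ zeros, for a total of $O(r^{3/2})$.

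Combined with Step 3, this shows that **every interval between $[-r,r]$ and $[-2\theta_0,2\theta_0]$ contains $m+o(m+\sqrt\ell)$ atoms.**

**Step 5: a law of large numbers in the intermediate zone.** We treat positive atoms. Negative atoms are handled by reflection. Put $\theta_1=B/2$, and let $\mu_n$ be the restriction of $\sqrt n\,s(t)\hat G(dt)$ to $[\theta_0,\theta_1]$.

*Reduction to $\mu_n$.* By (4), the function $V=\sqrt n(\hat f-f)/\sqrt f$ satisfies $|V|\lessapprox1$ on $[-B,B]$. By (11),
$$V(x)=\int_{|t|>r}u_t(x)\sqrt n\,s(t)\,\hat G(dt)+O(e^{-r^2}),\qquad x\in[2\theta_0,B].$$
The integrand is positive, so $\mu_n$ has mass $\lessapprox1$ on each unit interval. For the same $x$, formula (5) gives
$$u_t(x)\lesssim u_t(2\theta_0)e^{-(x-2\theta_0)^2/5}\ \ (t<\theta_0),\qquad u_t(x)\lesssim u_t(B)e^{-(B-x)^2/5}\ \ (t>\theta_1).$$
Consequently,
$$\Big|V(x)-\int u_t(x)\mu_n(dt)\Big|\lessapprox e^{-R^2/5},\qquad x\in[2\theta_0+R,\,B-R]. \tag{15}$$

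For real $a$ and complex $\zeta$, let $s_a(\zeta)=s(a)e^{(a-M)\zeta+\zeta^2/2}$, and define
$$u_{a,\zeta}(x)=\frac{\varphi_{a+\zeta}(x)}{s_a(\zeta)\sqrt{f(x)}}=u_a(x)e^{\zeta(x-2a+M)-\zeta^2},\qquad k_a(\zeta,t)=\int u_{a,\zeta}u_t,$$
$$Q_a(\zeta)=\frac{\sqrt nD(a+\zeta)}{s_a(\zeta)},\qquad Z_a(\zeta)=\sqrt n(P_n-P)\Big[\frac{\mathbf 1_{[-B,B]}u_{a,\zeta}}{\sqrt f}\Big].$$
From (5),
$$|u_{a,\zeta}(x)|\lesssim e^{|\zeta|^2-(x-2a-2\operatorname{Re}\zeta)^2/5},\qquad|k_a(\zeta,t)|\lesssim e^{2|\zeta|^2-(t-a)^2/5}. \tag{16}$$
Because $\Lambda'(x)\to M$, the following limits hold locally uniformly as $a\to\infty$:
$$u_{a,\zeta}(2a+y)\to(2\pi)^{-1/4}e^{-(y+M-2\zeta)^2/4},\qquad k_a(\zeta,a+t)\to K(\zeta-t). \tag{17}$$
Apply Lemma 4.1 to $\psi=u_{a,\zeta}\sqrt f$, and use (15) and (16). Whenever $a+\operatorname{Re}\zeta\in[\theta_0+R,\theta_1-R]$,
$$Q_a(\zeta)=Z_a(\zeta)-\int k_a(\zeta,t)\,\mu_n(dt)+O\big(e^{-R+2|\zeta|^2}\big). \tag{18}$$

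*Uniform integrability.* By (16), $\mathbb E|Z_a(\zeta)|\lesssim e^{|\zeta|^2}$. The mean value property over unit discs then gives
$$\mathbb E\sup_\zeta e^{-3|\zeta|^2}|Z_a(\zeta)|\lesssim1.$$
Suppose that $[j,j+1]\subset[\theta_0+R,\theta_1-R]$ contains an atom, and evaluate (18) there with $a=j$. The kernel is positive, and it is bounded below for $t\in[j,j+1]$. Hence
$$\mu_n([j,j+1])\lesssim1+\sup_{[0,1]}|Z_j|. \tag{19}$$
This bound is trivial if the interval has no atom.

Let $\mathcal A$ be the set of integers in $[\theta_0+3R,\theta_1-3R]$. For $a\in\mathcal A$, put $W_a=\sup_{|\zeta|\le R}e^{-3|\zeta|^2}|Q_a(\zeta)|$. The unit intervals not covered by (19) have mass $\lessapprox1$ and lie at distance at least $R$ from $a$. Thus (16), (18) and (19) imply $\mathbb E[W_a\mathbf 1_{\mathcal E}]\lesssim1$.

Let $L_a$ be the least integer $L\ge1$ with $Z_{a+L}(0)\le-1/2$. The functions $\mathbf 1_{[-B,B]}u_\theta/\sqrt f$ are $O(\sqrt ne^{-2b})$ and have means at most $1/s(\theta)$. By (16) and (17), Lemma 4.2 applies to them. So $\mathbb P(L_a>L)\le C_kL^{-k}$ for $L\le R$, and we may assume that $L_a\le R/3$ for all $a\in\mathcal A$.

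Positivity of the kernel in (18) gives $Q_{a+L_a}(0)\le-1/4$. Therefore $|Q_a(L_a)|\ge e^{-2ML_a}/4$. Let $T_a$ be the number of atoms in $[a,a+1)$. Applying (2) on the disc with center $L_a$ and radius $2L_a$ yields
$$T_a\lesssim L_a^2+\log(1+W_a),\qquad\text{so}\qquad\mathbb E[T_a^2\mathbf 1_{\mathcal E}]\lesssim1. \tag{20}$$

*Passage to the limit.* Take any sequences $a,a'\in\mathcal A$ with $|a-a'|\to\infty$. The summands of $Z_a$ tend to zero uniformly for bounded $\zeta$. By Lindeberg's theorem, (16), (17) and the supremum bound above, $(Z_a,Z_{a'})$ converges in law to two independent copies of $Z$. The topology is that of locally uniform convergence on $\mathbb C$.

By (19), the translates $\mu_n(a+\cdot)$ are tight in the vague topology. Let $(Z,\mu)$ be a joint subsequential limit. By (16)–(19), $Q_a$ converges along this subsequence to $Z-K*\mu$, and $\mu$ satisfies (3). Proposition 3.3 identifies $\mu=\mu_Z$. The same argument applies at $a'$.

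Pass to an almost surely convergent representation. By stationarity, $0$ and $1$ are almost surely not atoms of $\mu_Z$. Each real zero of the limit is double, so by Hurwitz's theorem a small neighborhood of it eventually contains at most one atom of $\mu_n(a+\cdot)$. Each such zero carries positive mass, so the neighborhood eventually contains at least one. Away from these zeros, $Q_a$ is eventually negative on $[0,1]$.

Hence $(T_a,T_{a'})$ converges in law to two independent copies of $\#(\operatorname{supp}\mu_Z\cap[0,1))$. In particular, (20) gives $\lambda<\infty$.

Since the sequences were arbitrary, for each fixed $J$ the average of $\min(T_a,J)$ over $\mathcal A$ has a convergent mean and a vanishing variance. The bound (20) lets us remove the truncation. Thus $|\mathcal A|^{-1}\sum_aT_a\to\lambda$ in probability, and
$$\sum_{a\in\mathcal A}T_a=(\lambda+o_P(1))\,b/2. \tag{21}$$

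**Step 6: the outer zone.** We bound the number of atoms in $[b/2-5R,\,b_+]$. On the strip $\mathcal S=\{b/2-7R<\operatorname{Re}z<b_++2\}$, consider
$$E(z)=\frac{D(z)}{\varphi(b_+-z)}=\int e^{(z-b_+)y-y^2/2}\,\nu(b_++dy).$$
For $v\ge0$ we have $w(b_+-v)\le e^{-b_+v/2+v^2/4+Mv/2}$. Lemma 4.1 therefore gives
$$|E(z)|\le|z|e^{CR^2}\quad\text{on }\mathcal S. \tag{22}$$

We next find three points at which $|E|\ge e^{-3R^2}$.

*Near the left edge.* Step 5 provides a real $z_1\in[b/2-6R,b/2-5R]$ with $\sqrt n|D(z_1)|\ge s(z_1)/4$. Since $\sqrt n\,\varphi_{z_1}(b_+)=s(z_1)u_{z_1}(b_+)\lesssim s(z_1)$, we have $|E(z_1)|\gtrsim1$.

*Near the right edge.* Take $z_2=b_++1$. All observations are at most $b_+$, so $D(z_2)+1\le e^{-1/2}(D(b_+)+1)\le e^{-1/2}$. Hence $|E(z_2)|\gtrsim1$.

*In the middle.* Let $\chi$ be the normal density with mean $4R^2/b$ and standard deviation $R/b$. Put $\beta=b_+-3b/4=b/4+O(1)$, and consider
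$$I=\int\chi(y)e^{-\beta y-y^2/2}\,\nu(b_++dy).$$
For $y>0$ the measure is minus Lebesgue measure, so this half-line contributes at most $-e^{-2R^2}$. For $y\le0$ we have $\chi(y)\le be^{-8R^2-4b|y|}$, so that half-line contributes $O(be^{-8R^2})$. By Fourier inversion,
$$\tfrac12e^{-2R^2}\le|I|\le\int|E(3b/4+i\xi)|\,e^{-\xi^2R^2/(2b^2)}\,d\xi.$$
By (22), the range $|\xi|>C_1b$ contributes at most $e^{-3R^2}$ if $C_1$ is large. Thus $|E(z_3)|\ge e^{-3R^2}$ for some $z_3=3b/4+i\xi$ with $|\xi|\le C_1b$.

Let $\pi W$ be the width of $\mathcal S$, and measure real parts from its left edge. The Green function is
$$\mathcal G(x+iy,x')=\frac12\log\Big(1+\frac{2\sin(x/W)\sin(x'/W)}{\cosh(y/W)-\cos((x-x')/W)}\Big).$$
Let $t\in\mathcal S$ be real, at distance $v\ge1$ from the boundary. Then $\mathcal G(z_3,t)\gtrsim v/b$ and $\mathcal G(z_1,t)+\mathcal G(z_2,t)\gtrsim\min(1/v,1/R)$. The sum of the three Green functions is therefore $\gtrsim b^{-1/2}$.

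Apply (2) to $E(z)/z$ at the three points. The outer zone contains $O(R^2\sqrt b)=o(b)$ atoms, and the same holds on the negative side.

**Step 7: adding the zones.** Steps 3 and 4, the estimate (21) on both half-lines, and Step 6 give
$$N_n=m+\lambda b+o_P(m+b).\qquad∎$$

## A Proof of Lemma 3.2

**Step 1: the interpolation inequality.** Let $\gamma$ be the density of $\mathcal N(x,\sigma^2)$, and let $\|\cdot\|$ be the norm of $L^2(\gamma)$. For an integer $\alpha\ge2$, the one-dimensional inequality of Yakovlev, Markovich and Puchkin (2025) reads
$$\|u'\|^2\le\frac\alpha{\sigma^2}\big(\|u\|^2+\sigma^{2\alpha}\|u^{(\alpha)}\|^2\big)^{1/\alpha}\|u\|^{2-2/\alpha}. \tag{23}$$
We recall their argument. If $c_j$ are the orthonormal Hermite coefficients of $u$, then
$$\sigma^{2k}\|u^{(k)}\|^2=\sum_jj(j-1)\cdots(j-k+1)\,c_j^2.$$
Hölder's inequality bounds $\sum jc_j^2$ by $(\sum j^\alpha c_j^2)^{1/\alpha}(\sum c_j^2)^{1-1/\alpha}$. It remains to use $j^\alpha\le\alpha^\alpha\big(1+j(j-1)\cdots(j-\alpha+1)\big)$.

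**Step 2: choosing the order.** Set $L=\log(1/\varepsilon)$, $\sigma^2=1/L$, $\alpha=\lfloor L\rfloor-1$ and $h=p-q$. Fourier inversion gives $\|h^{(j)}\|_\infty\le\sqrt{j!}$. For $u=h$ and for $u=h'$, the bracket in (23) is therefore at most $2$. Since $\varepsilon^{-1/\alpha}\lesssim1$, we get $\|u'\|^2\lesssim L^2(\|u\|^2+\varepsilon^4)$ in both cases. The Sobolev inequality on $[x-\sigma,x+\sigma]$ yields
$$h(x)^2+h'(x)^2\lesssim\|h\|^2+\|h'\|^2+\|h''\|^2\lesssim L^4(\|h\|^2+\varepsilon^4).$$

**Step 3: bounding the weighted norm.** Split the integral defining $p'(y)$ at $|y-t|=2\sqrt L$. This gives $|p'|\le2\sqrt L\,(p+\varepsilon^2)$, so $\log(p+\varepsilon^2)$ is $2\sqrt L$-Lipschitz. The same holds for $q$. Therefore
$$\|h\|^2\le2\varepsilon^2\sup_y\gamma(y)(p+q)(y)\lesssim\sqrt L\,\varepsilon^2\big(q(x)+|h(x)|+\varepsilon^2\big).$$
Combining the last two displays and solving the resulting quadratic inequality proves the lemma. ∎

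## B Proof of Proposition 3.3

Let $\mathcal Z$ be the linear space of entire functions $Y$ that are real and $O((1+|x|)^{1/4})$ on $\mathbb R$, and satisfy
$$\iint|Y(x+iy)|^2e^{-2y^2}(1+x^2+y^2)^{-2}dx\,dy<\infty.$$
This space contains $\mathbb H$. It contains $Z$ almost surely, by the Borel–Cantelli lemma and the identity $\mathbb E|Z(x+iy)|^2=e^{2y^2}$.

**Step 1: existence.** Let $Y\in\mathcal Z$. If $Y=K*\mu$ on $\operatorname{supp}\mu$, positivity of $K$ gives
$$\mu([j,j+1])\le e^{1/2}\sup_{[j,j+1]}|Y|. \tag{24}$$
Minimize $\frac12\int K*\mu\,d\mu-\int Y\,d\mu$ over nonnegative measures on $[-T,T]$. The functional is coercive and strictly convex, so its minimizer is unique and depends continuously on $Y$. The minimizer satisfies (3) on $[-T,T]$, and hence (24). Every vague limit point as $T\to\infty$ solves the problem for $Y$.

**Step 2: uniqueness and stability.** Let $\mu$ and $\mu'$ solve the problems for $Y$ and $Y+h$, where $h=\kappa*u\in\mathbb H$. Put
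$$\omega=\mu'-\mu,\qquad v=\kappa*\omega,\qquad\chi(x)=(1-|x|/T)_+.$$
The conditions (3) imply $\int\chi^2(K*\omega-h)\,d\omega\le0$. Equivalently,
$$\int(v-u)\,\kappa*(\chi^2\omega)\le0.$$
We have $|\chi^2(t)-\chi^2(x)|\le2\chi(x)|t-x|/T+(t-x)^2/T^2$. With (24), this gives
$$\big|\kappa*(\chi^2\omega)-\chi^2v\big|(x)\le C\,T^{1/4}\Big(\frac{\chi(x)}T+\frac{e^{-(|x|-T)_+}}{T^2}\Big), \tag{25}$$
where $C$ depends on $Y$ and $h$. Since $v=O((1+|x|)^{1/4})$, it follows that, as $T\to\infty$,
$$\|\chi v\|_2^2\le\|u\|_2\|\chi v\|_2+o(1)(1+\|\chi v\|_2).$$
Thus $\|v\|_2\le\|u\|_2$, that is,
$$\|K*(\mu'-\mu)\|_{\mathbb H}\le\|h\|_{\mathbb H}. \tag{26}$$
Gaussian convolution is injective on tempered measures, so the case $h=0$ proves uniqueness. The minimizers of Step 1 therefore converge to the solution $\mu_Y$, which is consequently measurable in $Y$.

The estimate (25) also gives $\int\chi^2g\,d\omega\to\langle g,K*\omega\rangle_{\mathbb H}$ for $g\in\mathbb H$. If $g\ge0$ on $\mathbb R$ and $g$ vanishes on $\operatorname{supp}\mu$, monotone convergence yields
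$$\langle g,K*(\mu'-\mu)\rangle_{\mathbb H}=\int g\,d\mu'. \tag{27}$$

**Step 3: directional derivatives.** For $h\in\mathbb H$ and $\varepsilon\ne0$, let
$$q_\varepsilon=\varepsilon^{-1}K*(\mu_{Z+\varepsilon h}-\mu_Z).$$
Fix $h$ and $\theta\in\mathbb R$. By (26), the function $\varepsilon\mapsto K*\mu_{Z+\varepsilon h}(\theta)$ is Lipschitz, hence differentiable almost everywhere. By Fubini's theorem and the Cameron–Martin theorem, it is almost surely differentiable at $0$.

Apply this to all rational $\theta$ and a countable dense set of directions. The bound (26) extends the conclusion to every direction. Thus, almost surely, for every $h\in\mathbb H$ the quotients $q_\varepsilon$ have a two-sided weak limit in $\mathbb H$ as $\varepsilon\to0$. Weak convergence in $\mathbb H$ implies locally uniform convergence of all derivatives.

**Step 4: nondegeneracy.** Let $Q=Z-K*\mu_Z$. By (24), $Q\in\mathcal Z$. It is not identically zero, because $Z$ takes negative values. Let $\theta_*$ be a real zero, of multiplicity $2j$. By (1), the function $Q(z)/(z-\theta_*)^{2i}$ lies in $\mathbb H$ for $1\le i\le j$.

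Suppose that $\theta_*$ is not an atom. Take
$$h=K(\cdot-\theta_*),\qquad g=-Q/(\cdot-\theta_*)^{2j}.$$
For $\varepsilon>0$, the solution for $Z+\varepsilon h$ is $\mu_Z+\varepsilon\delta_{\theta_*}$. Hence $\langle g,q_\varepsilon\rangle_{\mathbb H}=g(\theta_*)>0$. For $\varepsilon<0$, identity (27) gives $\langle g,q_\varepsilon\rangle_{\mathbb H}\le0$. This contradicts Step 3.

Now suppose that $\theta_*$ is an atom and $j\ge2$. Take $h=-Q/(\cdot-\theta_*)^{2j-2}$. This function is nonnegative, vanishes on $\operatorname{supp}\mu_Z$, and has $h''(\theta_*)>0$. For $\varepsilon<0$ the solution is unchanged. By Step 3, $q_\varepsilon\to0$ weakly as $\varepsilon\downarrow0$.

Let $t$ be an atom of $\mu_{Z+\varepsilon h}$ in a small fixed neighborhood $U$ of $\theta_*$. It maximizes $Q+\varepsilon(h-q_\varepsilon)$. For small $\varepsilon>0$, therefore,
$$0\ge Q''(t)+\varepsilon\big(h''(t)-q_\varepsilon''(t)\big)\ge-C(t-\theta_*)^2+c\varepsilon.$$
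It follows that $h(t)\ge c'\varepsilon$. By (24) and uniqueness, $\mu_{Z+\varepsilon h}\to\mu_Z$ vaguely, so the mass of $U$ stays bounded below. Then (27) shows that $\langle h,q_\varepsilon\rangle_{\mathbb H}$ stays bounded away from zero. This contradicts the weak convergence. ∎

## C Proofs of the lemmas from Section 4

### C.1 Proof of Lemma 4.1

Partition $\mathbb R$ into intervals $J$ of length between $1/(2b)$ and $1/b$, with $\pm B$ among the endpoints. On each of them, $w$ varies by a bounded factor. If a signed measure $\omega$ satisfies $|\omega(I)|\le A$ for all subintervals $I\subset J$, integration by parts gives
$$\Big|\int_J\psi\,d\omega\Big|\le A\Big(\sup_J|\psi|+\int_J|\psi'|\Big)\lesssim Ab\int_J[\psi]. \tag{28}$$

Put $\delta=\hat f/f-1$, so that
$$\tau=\frac{P_n-P}f-\delta\,dx,\qquad\nu-\tau=-\frac\delta{1+\delta}\,\tau.$$
Suppose first that $nf\ge\ell^{C_2}$ on $J$, where $C_2$ is a large constant. This includes every $J\subset[-B,B]$. By (4), $|\delta|+|\delta'|\lessapprox w$ and $|\delta|\le1/2$ on $J$. The third property of $\mathcal E$ and the first inequality in (28), applied to subintervals, give successively
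$$|\tau(I)|\lessapprox w,\qquad|(\nu-\tau)(I)|\lessapprox w^2,\qquad I\subset J.$$
On the remaining intervals, $|\nu|(J)\lesssim1\lessapprox w$. Sum (28) over the partition, and use $w\le e^{-2b}$ on $[-B,B]$. Both assertions follow. ∎

### C.2 Proof of Lemma 4.2

Let $Y_i=\sqrt n(P_n-P)g_i$ and
$$S=\sum_{i=1}^L(Y_i+\tfrac12)(Y_i-1)^2=\sum_{i=1}^L\big(Y_i^3-\tfrac32Y_i^2+\tfrac12\big).$$
On the event in the lemma, $S\ge0$.

Let $S^\circ$ be the same polynomial of a centered Gaussian vector with the covariance of $(Y_i)$. Then $\mathbb ES^\circ\le-0.85L$, and Wick's formula gives $\operatorname{Var}S^\circ\lesssim L$. All moment norms of Gaussian polynomials of bounded degree are comparable (Janson, 1997, Theorem 5.10). Hence $\mathbb E(S^\circ-\mathbb ES^\circ)^{2k}\le C_kL^k$.

The joint cumulants of the $Y_i$ of any fixed order $j\ge3$ are
$$O\big(n^{1-j/2}(\sqrt ne^{-b})^{j-2}\big)=O(e^{-b}).$$
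Their mixed moments of fixed order therefore differ from the Gaussian ones by $O(e^{-b})$. Since $L\le b$,
$$\mathbb E(S-\mathbb ES^\circ)^{2k}\le C_k\big(L^k+L^{2k}e^{-b}\big)\le C_k'L^k.$$
Markov's inequality gives $\mathbb P(S\ge0)\le C_k''L^{-k}$. ∎
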